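\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{label=(\roman*),leftmargin=0.8cm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\mov}{mov}
\DeclareMathOperator{\gr}{gr}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
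\newcommand{\C}{\mathbb{C}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\scD}{\mathcal{D}}
\newcommand{\scE}{\mathcal{E}}
\newcommand{\scF}{\mathcal{F}}
\newcommand{\scG}{\mathcal{G}}
\newcommand{\scJ}{\mathcal{J}}
\newcommand{\scK}{\mathcal{K}}
\newcommand{\scL}{\mathcal{L}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\scV}{\mathcal{V}}
\newcommand{\mfa}{\mathfrak{a}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{Canonical K\"ahler metrics on Mori fibre spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An optimal symplectic connection is a canonical relatively K\"ahler metric on a holomorphic submersion whose fibres all carry canonical metrics. The Fano fibrations produced by the minimal model programme typically have singular and K-unstable fibres. We study a Monge-Amp\`ere equation on the total space of an arbitrary Fano fibration, which asks that the metric be K\"ahler-Einstein modulo the base, with prescribed pushforward volume form.

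Our main result is the Yau-Tian-Donaldson correspondence for this equation: a solution exists if and only if the fibration is K-polystable with respect to horizontal valuations, and it is unique up to automorphisms of the fibration. The total space may be klt, the base has any dimension, and nothing is assumed about the fibres. In adiabatic classes, slope stability implies existence, which implies slope semistability. In particular, a threefold Mori fibre space over a curve or surface carries canonical metrics whenever its generic fibre is not a projective space or a quadric surface. On submersions without continuous automorphisms, optimal symplectic connections are precisely the smooth adiabatic limits of these metrics, up to forms from the base.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi: X \to B$ be a \emph{Fano fibration}: a surjective morphism with connected fibres between normal complex projective varieties, with $X$ klt and $-K_X$ relatively ample. We polarise $X$ by an ample $\Q$-line bundle $L$ such that $K_X+L$ is pulled back from $B$, and fix a K\"ahler metric $\omega_B$ on $B$. Mori fibre spaces are of this form, so every uniruled variety has such a birational model. We ask for a canonical K\"ahler metric in $c_1(L)$ adapted to $\pi$, and for an algebraic criterion for its existence. Three cases suggest what to expect.
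\begin{enumerate}
\item If $X=B$, Yau's theorem gives a unique metric with volume form proportional to that of $\omega_B$ \cite{yau}.
\item If $B$ is a point, the canonical metric is K\"ahler-Einstein, and it exists exactly when $X$ is K-polystable \cite{CDS, tian, li-uniform, LXZ}.
\item If $\pi$ is a submersion with K\"ahler-Einstein fibres, whose automorphism groups have constant dimension, Dervan and Sektnan single out the \emph{optimal symplectic connections} among relatively K\"ahler metrics \cite{DS-osc}. These generalise Hermite-Einstein metrics, and are unique up to automorphisms and pullbacks from $B$ \cite{DS-unique}.
\end{enumerate}

The theory in (iii) has since been developed by Hallam \cite{hallam}, McCarthy \cite{mccarthy}, Ortu \cite{ortu} and Ortu-Sektnan \cite{OS}, and now allows fibres which degenerate smoothly to manifolds with canonical metrics. It remains confined to submersions, although stability of fibrations makes sense far more generally \cite{DS-moduli, hattori}. Already a conic bundle with one singular fibre lies outside it.

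We therefore do not ask the metric to be canonical on each fibre. Write $n = \dim B$ and $N=m+n=\dim X$. We call $\omega \in c_1(L)$ a \emph{$\pi$-Einstein metric} if
\begin{equation}\label{eq:intro}
\Ric \omega = \omega + \pi^*\theta, \qquad \pi_*(\omega^N) = c\,\omega_B^n
\end{equation}
for some closed $(1,1)$-current $\theta$ on $B$, with $c$ a topological constant. The current $\theta$ is not prescribed: it is a Lagrange multiplier for the second condition. Definition \ref{def:metric} gives the precise meaning in the presence of singularities. In cases (i) and (ii) one recovers the classical equations.

The algebraic counterpart involves \emph{horizontal valuations}, by which we always mean non-trivial quasi-monomial valuations on $\C(X)$ that are trivial on $\C(B)$. Such a valuation $v$ has a log discrepancy $A(v)$ and an expected vanishing order $S(v)$ with respect to $L$. We say that $(X,L)$ is \emph{K-polystable over $B$} if $A(v) \geq S(v)$ for all horizontal $v$, with equality only when $v$ is induced by a torus in $\Aut_0(\pi)$, the identity component of the group of automorphisms of $X$ over $B$. Our main result is the following.

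\begin{theorem}\label{thm:main} For any polarised Fano fibration, the following are equivalent:
\begin{enumerate}
\item $c_1(L)$ contains a $\pi$-Einstein metric;
\item $(X,L)$ is K-polystable over $B$;
\item the Ding functional $\scD$ of the fibration is coercive modulo $\Aut_0(\pi)$.
\end{enumerate}
\end{theorem}

\noindent The fibres may be K-unstable, non-reduced or of excess dimension. Note that existence does not depend on $\omega_B$. The metrics have bounded potentials, and are smooth near every smooth fibre over $B_{\rm reg}$. They are canonical in the same sense as optimal symplectic connections.

\begin{theorem}\label{thm:unique} If $\omega,\omega' \in c_1(L)$ are $\pi$-Einstein, then $\omega' = g^*\omega$ for some $g \in \Aut_0(\pi)$. Moreover $\Aut_0(\pi)$ is reductive, and the stabiliser of $\omega$ is a maximal compact subgroup.
\end{theorem}

Now let $n\geq 1$, let $\beta$ be a very ample line bundle on $B$, and consider the adiabatic polarisations $L_k = L+k\pi^*\beta$. In Section \ref{sec:adiabatic} we define \emph{slope stability} of $\pi$. It requires the generic fibre to be K-semistable, and imposes a slope inequality on subsheaves of $\pi_*(pL)$ for each valuation that obstructs its K-stability. For projective bundles it is Mumford stability.

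\begin{theorem}\label{thm:slope} If $\pi$ is slope stable, then $c_1(L_k)$ contains a unique $\pi$-Einstein metric for all $k \gg 0$. If $c_1(L_k)$ contains a $\pi$-Einstein metric for arbitrarily large $k$, then $\pi$ is slope semistable.
\end{theorem}

\noindent No uniformity is assumed in the stability condition. Often it can be verified on the generic fibre $X_\eta$ alone.

\begin{corollary}\label{cor:mori} Suppose $X_\eta$ is geometrically K-polystable and admits no non-trivial $\mathbb G_m$-action over $\C(B)$. Then $c_1(L_k)$ contains a unique $\pi$-Einstein metric for all $k\gg0$. This applies to every terminal threefold Mori fibre space with $\dim B>0$ whose generic fibre is not $\pr^1$, $\pr^2$ or a quadric surface over $\C(B)$.
\end{corollary}

Our last result explains how case (iii) fits into the picture.

\begin{theorem}\label{thm:osc} Suppose $\pi$ is a submersion of smooth varieties with $\dim \Aut(X_b)$ independent of $b$, and $\omega_B \in c_1(\beta)$.
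\begin{enumerate}
\item If $\omega_k \in c_1(-K_{X/B}+k\beta)$ are $\pi$-Einstein, and $\omega_k - k\omega_B$ converges smoothly to a relatively K\"ahler form $\omega_X$ as $k\to\infty$, then $\omega_X$ is an optimal symplectic connection.
\item If $\omega_X\in c_1(-K_{X/B})$ is an optimal symplectic connection and $\Aut_0(\pi)$ is trivial, then the $\omega_k$ exist for $k \gg 0$, and $\omega_k - k\omega_B$ converges smoothly to $\omega_X + \pi^*dd^cf$ for some $f\in C^\infty(B)$.
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{thm:main} follows the variational strategy of Berman-Boucksom-Jonsson \cite{BBJ}, in the form given by Darvas-Zhang \cite{DZ}, from whom we take the use of Legendre transforms of rays. The stability condition is modelled on the criterion of Fujita and Li \cite{fujita, li-valuative}, and the principle that polystability with respect to a large enough class of degenerations implies coercivity appears in \cite{BJ-ytd}. There are two main points. The first is that a destabilising ray lies below the ray of a \emph{single} horizontal valuation, for which we use a theorem of Xu \cite{xu} on the generic fibre. The second is that the vector fields which Berndtsson's theorem \cite{berndtsson} produces on almost every fibre glue to a holomorphic vector field on all of $X$. Theorem \ref{thm:slope} combines the generic limit argument of Blum-Jonsson \cite{BlJ} with Grothendieck's boundedness lemma.

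The fibrewise normalised measure underlying \eqref{eq:intro} also occurs in the relative K\"ahler-Ricci flow \cite{berman, naumann}. Twisted K\"ahler-Einstein metrics on the \emph{base} of a Fano fibration are constructed in \cite{ZZ, bednarek}. Other notions of K-stability have been introduced for Fano fibrations over affine cones \cite{SZ} and for adjoint foliated structures \cite{papazachariou}.

We mention two things that are not proved here. When $B$ is a point, finite generation \cite{LXZ} identifies our condition with K-polystability for test configurations; we make no such claim for general $B$. We also do not compare slope stability with the notion of \cite{DS-moduli}.

\vspace{4mm} \noindent {\bf Outline:} Section \ref{sec:prelims} fixes notation and states the results we quote. Section \ref{sec:ding} develops the variational theory and proves Theorem \ref{thm:unique}. Theorem \ref{thm:main} is proved in Section \ref{sec:existence}, and the results on adiabatic classes in Section \ref{sec:adiabatic}.

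\section{Preliminaries}\label{sec:prelims}

\subsection{Fano fibrations}

We use $dd^c = \frac{i}{2\pi}\partial\bar\partial$. Smooth forms and metrics on singular varieties are locally restrictions from an ambient manifold. The integer $p$ is always sufficiently divisible, and $R_p = H^0(X,pL)$. We fix a log resolution $\rho: Y \to X$ which is an isomorphism over $X_{\rm reg}$, and a dense Zariski open $B^\circ \subset B_{\rm reg}$ over which $\pi$ is flat and $\rho$ is a fibrewise log resolution. The fibres $X_b$, $b\in B^\circ$, are klt Fano varieties. Let $\mu$ be the probability measure proportional to $\omega_B^n$.

Write $K_X + L \sim_\Q \pi^*D_B$. Choose a smooth metric on $L$ with K\"ahler curvature $\omega_0$, and a smooth metric on $D_B$. These induce a metric on $-K_X$, hence a measure $dV$ on $X$. As $X$ is klt, $dV$ has $L^q$ density on $Y$ for some $q>1$. Disintegrate $dV = \int_B dV_b\,d\mu(b)$. Up to scale, $dV_b$ is the measure induced by our metric on $L|_{X_b} = -K_{X_b}$. For $\phi \in \PSH = \PSH(X,\omega_0)$ put
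$$\ell_\phi(b) = -\log \int_{X_b} e^{-\phi}dV_b, \qquad \nu_\phi = e^{-\phi+\pi^*\ell_\phi}dV.$$
When $\ell_\phi$ is finite almost everywhere, $\pi_*\nu_\phi = \mu$. Let $\MA(\phi) = (\omega_0+dd^c\phi)^N/L^N$ be the non-pluripolar Monge-Amp\`ere measure.

\begin{definition}\label{def:metric} A \emph{$\pi$-Einstein metric} is a current $\omega_0+dd^c\phi$, with $\phi\in\PSH$ bounded, such that
\begin{equation}\label{eq:MA}\MA(\phi) = \nu_\phi.\end{equation}
\end{definition}

\noindent This is the potential form of \eqref{eq:intro}. Indeed, the first equation there says that $\log(\MA(\phi)/e^{-\phi}dV)$ is constant on fibres, and the second then identifies it with $\ell_\phi$.

The group $G = \Aut_0(\pi)$ acts canonically on $K_X$ and $\pi^*D_B$, hence on $R_p$. It is therefore a linear algebraic group. Pulling back metrics on $L$ defines $g\cdot\phi$ for $\phi\in\PSH$, with $g^*(e^{-\phi}dV) = e^{-g\cdot\phi}dV$. Thus $\ell_{g\cdot\phi} = \ell_\phi$, and $G$ preserves \eqref{eq:MA}.

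\subsection{Pluripotential theory}\label{sec:pluri}

The following facts are found in \cite{BEGZ, BBGZ, BBEGZ, DDL}, applied to the semipositive and big form $\rho^*\omega_0$. The Monge-Amp\`ere energy $E$ is the primitive of $\MA$ with $E(0)=0$. It is increasing, concave, upper semicontinuous in $L^1$ and continuous along monotone sequences in $\scE^1 = \{E>-\infty\}$. We put $J(\phi) = \sup\phi - E(\phi)$. The sets $$\scE^1_C = \{\sup \phi \leq C,\ E(\phi)\geq -C\}$$ are $L^1$-compact, and $\phi \mapsto e^{-\phi}\in L^r(dV)$ is continuous on them for every $r<\infty$. Elements of $\scE^1$ have zero Lelong numbers on every smooth model of $X$, and are bounded if their Monge-Amp\`ere measure has $L^q$ density with $q>1$.

A path $\phi_t$ is a \emph{subgeodesic} if $\phi_{\mathrm{Re}\,\zeta}(x)$ is $\omega_0$-psh in $(x,\zeta)$. Bounded potentials $\phi_0,\phi_T$ are joined by a \emph{geodesic}, the largest subgeodesic with at most these boundary values. It is Lipschitz in $t$ with constant $T^{-1}\sup|\phi_T-\phi_0|$, and $E$ is affine along it.

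\subsection{Positivity of direct images}

We use two forms of Berndtsson's positivity theorem. The first is applied on the fibres.

\begin{theorem}[{\cite{berndtsson}, \cite[Section 5, Appendix C]{BBEGZ}}]\label{thm:bo}
Let $\phi_t$ be a subgeodesic of metrics on $-K_F$, with $F$ a klt Fano variety. Then $-\log\int_F e^{-\phi_t}$ is convex. Suppose it is affine on $[0,T]$, with $\phi_t$ bounded and Lipschitz in $t$. Then there is a holomorphic one-parameter group $g_\zeta\in\Aut(F)$ and $c \in\R$ such that $\phi_t = g_\zeta^*\phi_0+ct$ whenever $t=\mathrm{Re}\,\zeta\in[0,T]$.
\end{theorem}

\begin{theorem}[{\cite{BP}, \cite[Theorem 21.1]{HPS}}]\label{thm:bp}
Let $f:Y'\to Z$ be a projective surjective morphism of complex manifolds, and $M$ a line bundle on $Y'$ with a psh metric whose multiplier ideal is trivial. Then the fibrewise $L^2$-metric on $f_*(K_{Y'/Z}+M)$ agrees almost everywhere with a semipositive singular metric, meaning that $\log\|\xi\|$ is psh for each local section $\xi$ of the dual.
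\end{theorem}

We apply this over a ball $U\subset B_{\rm reg}$, where $L\sim_\Q -K_X$, with $M = -K_Y+\lceil K_{Y/X}\rceil+p\rho^*L$ and $p\geq 0$. This is the sum of $(p+1)\rho^*L$ and a klt snc boundary, and its adjoint direct image is $\scV_p = \pi_*(pL)$. Hence for a bounded subgeodesic $\phi_t$, the metric
\begin{equation}\label{eq:L2}\|s\|^2_{b,\zeta} = \int_{X_b}|s|^2e^{-(p+1)\phi_t}dV_b, \qquad t = \mathrm{Re}\,\zeta,\end{equation}
on $\scV_p$ is semipositive in $(b,\zeta)$, after multiplication by a smooth positive function of $b$.

\begin{lemma}\label{lem:qpsh} If $\phi\in\PSH$ is bounded, $\ell_\phi$ agrees almost everywhere with a quasi-psh function on $B$. In particular $\ell_0$ is bounded above and $\mu$-integrable.
\end{lemma}

\begin{proof} Take $p=0$ above. The smooth factor accounts for the metric on $D_B$, of curvature $\theta_0$ say, and for the density of $\mu$. This gives $dd^c\ell_\phi \geq -\theta_0-\Ric\omega_B$ on $B_{\rm reg}$. By the Gauss equation in local embeddings, $\Ric\omega_B\leq C\omega_B$. So $\ell_\phi$ is $C'\omega_B$-psh on $B_{\rm reg}$, and extends to $B$ by normality.
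\end{proof}

\subsection{Valuations and stability}\label{sec:val}

A horizontal valuation $v$ is monomial, with weights $a_i>0$, along a component $Z$ of an snc intersection $E_1\cap\dots\cap E_r$ on a smooth model dominating $Y$, where $Z$ dominates $B$. Its log discrepancy is $A(v) = \sum a_iA_X(E_i)$. Since $X$ is klt, the log discrepancy over $Y$ satisfies $A_Y\leq CA$. Set $F^\lambda R_p = \{s: v(s)\geq\lambda\}$ and
$$\vol(v\geq\lambda) = \lim_p \frac{\dim F^{p\lambda}R_p}{p^N/N!},\qquad S(v) = \frac1{L^N}\int_0^{T(v)}\vol(v\geq\lambda)\,d\lambda,$$
where $T(v) = \sup\{v(s)/p : 0\neq s\in R_p\}$ \cite{BlJ}.

We call $v$ a \emph{product} valuation if there are a torus in $G$, a real cocharacter $\xi$ of it and $c\in\R$, such that
\begin{equation}\label{eq:product} v(s) = \min\{\langle\chi,\xi\rangle : s_\chi\neq0\}+pc\end{equation}
for each non-zero $s\in R_p$, with weight decomposition $s=\sum s_\chi$.

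\begin{definition} $(X,L)$ is \emph{K-polystable over $B$} if $A(v)\geq S(v)$ for all horizontal valuations, with equality only for product valuations.
\end{definition}

For $\psi\in\PSH$, let $v(\psi)$ be the generic Kiselman number of $\psi$ along $Z$, normalised by $v(\log|f|^2)=v(f)$; see \cite[Section 3]{JM}. It is additive, homogeneous and decreasing in $\psi$. In a unit polydisc centred at a general point of $Z$, with $E_i=\{z_i=0\}$, convexity of $\sup\psi$ in the logarithms of the radii gives
\begin{equation}\label{eq:kiselman}\psi\leq0,\quad v(\psi)\geq\lambda\geq 0\quad\Longrightarrow\quad\psi\leq\lambda\max_i a_i^{-1}\log|z_i|^2.\end{equation}
If $\scJ_p(\psi)$ is the multiplier ideal of $p\rho^*\psi$ on $Y$, Demailly's estimates read
\begin{equation}\label{eq:demailly} p\,v(\psi)-A_Y(v)\leq v(\scJ_p(\psi))\leq p\,v(\psi).\end{equation}

Finally, we need Xu's solution of the weak Jonsson-Musta\c t\u a conjecture.

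\begin{theorem}[{\cite[Theorem 1.1]{xu}}]\label{thm:xu}
Let $\mfa_\bullet$ be a non-zero graded sequence of ideals on $X_\eta$ with $\lct(\mfa_q)\leq1/q$ for all $q$. Then there is a horizontal valuation $w$ with $A(w)\leq1$ and $w(\mfa_q)\geq q$ for all $q$.
\end{theorem}

\noindent Xu gives a quasi-monomial valuation computing $\lct(\mfa_\bullet)=\sup_q q\lct(\mfa_q)$ over the algebraic closure of $\C(B)$. Its restriction to $\C(X)$ is quasi-monomial with the same log discrepancy, and we rescale it so that $w(\mfa_\bullet)=1$.

\section{$\pi$-Einstein metrics on Fano fibrations}\label{sec:ding}

\subsection{The Ding functional}

\begin{definition} For $\phi\in\scE^1$ put
$$\scL(\phi) = \int_B\ell_\phi\,d\mu,\qquad \scD(\phi) = \scL(\phi)-E(\phi).$$
We say the \emph{Ding functional} $\scD$ is \emph{coercive} if it is $G$-invariant and, for some $\epsilon,C>0$, we have $\scD(\phi)\geq\epsilon\inf_{g\in G}J(g\cdot\phi)-C$ on $\scE^1$.
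\end{definition}

\noindent The functional $\scL$ is increasing and always $G$-invariant, and $\scD$ is unchanged by adding constants.

\begin{lemma}\label{lem:L} The functional $\scL$ is finite and $L^1$-continuous on each $\scE^1_C$. It is convex along subgeodesics in $\scE^1$, and along a subgeodesic ray
\begin{equation}\label{eq:slopes}\lim_{t\to\infty}\frac{\scL(u_t)}t = \int_B\lim_{t\to\infty}\frac{\ell_{u_t}}t\,d\mu.\end{equation}
\end{lemma}

\begin{proof} If $\phi,\psi\leq0$, then $e^{\ell_0-\ell_\phi}$ and $e^{\ell_0-\ell_\psi}$ are at least one. Hence
$$\int_B|\ell_\phi-\ell_\psi|\,d\mu\leq\int_B|e^{\ell_0-\ell_\phi}-e^{\ell_0-\ell_\psi}|\,d\mu\leq e^{\sup\ell_0}\int_X|e^{-\phi}-e^{-\psi}|\,dV,$$
which proves the first claim. By Theorem \ref{thm:bo}, $\ell_{u_t}(b)$ is convex in $t$ for almost every $b$. So $\scL$ is convex, and \eqref{eq:slopes} is monotone convergence for $(\ell_{u_t}-\ell_{u_1})/(t-1)$.
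\end{proof}

\begin{proposition}\label{prop:min} The minimisers of $\scD$ on $\scE^1$ are exactly the bounded solutions of \eqref{eq:MA}. They define smooth K\"ahler metrics over the open subset of $B_{\rm reg}$ above which $\pi$ is smooth.
\end{proposition}

\begin{proof} Let $\phi$ be a minimiser, $f$ a continuous function, and $P$ the $\omega_0$-psh envelope. As $\scL$ is increasing,
$$\scL(\phi+sf)-E(P(\phi+sf))\geq\scD(P(\phi+sf))\geq\scD(\phi),$$
with equality at $s=0$. The derivative of $E(P(\phi+sf))$ at $s=0$ is $\int f\MA(\phi)$ \cite[Lemma 4.2]{BBGZ}, and that of $\scL(\phi+sf)$ is $\int f\nu_\phi$. So \eqref{eq:MA} holds. Since $\ell_\phi\leq\ell_0+\sup\phi$, the measure $\nu_\phi$ has $L^q$ density for some $q>1$, and $\phi$ is bounded.

Conversely, let $\phi_t$ be the geodesic from a bounded solution $\phi_0$ to a bounded potential. At $t=0$, the right derivative of $E$ is at most $\int\dot\phi_0\MA(\phi_0)$ by concavity, and that of $\scL$ is $\int\dot\phi_0\nu_{\phi_0}$ by dominated convergence. The convex function $\scD(\phi_t)$ is thus non-decreasing. Approximating $\psi\in\scE^1$ by $\max(\psi,-j)$ shows that $\phi_0$ is a minimiser.

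By Lemma \ref{lem:qpsh}, the density of $\nu_\phi$ on $Y$ is $e^{\psi^+-\psi^-}$ with $\psi^\pm$ quasi-psh and $e^{-\psi^-}\in L^q$. Here $\psi^-$ is $\phi$ plus a term smooth over $X_{\rm reg}$. For such an equation $\Delta\phi=O(e^{-\psi^-})$ locally on the ample locus \cite[Appendix B]{BBEGZ}, so $\Delta\phi$ is locally bounded on $X_{\rm reg}$. Near a smooth fibre $\ell_\phi$ is as regular as $\phi$, so the density is positive and H\"older. Then $\phi\in C^{2,\alpha}$ there by \cite{wang}, and Schauder estimates give smoothness.
\end{proof}

\subsection{Uniqueness and automorphisms}

Theorem \ref{thm:bo} will give automorphisms of almost every fibre, with no information on how they vary. The following Lemma supplies it. The use of curvature for weakly differentiable metrics follows Raufi \cite{raufi}.

\begin{lemma}\label{lem:matrix} Let $h(b,\zeta)$ be a positive Hermitian matrix function on the product of a ball and a vertical strip, with $h$ and $h^{-1}$ bounded, such that $\xi^*h\xi$ is psh for every local holomorphic vector $\xi$. Suppose $h=h_0(b)e^{t\Xi(b)}$ almost everywhere, where $t=\mathrm{Re}\,\zeta$. Then $\Xi$ agrees almost everywhere with a holomorphic function.
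\end{lemma}

\begin{proof} Bounded psh functions lie in $W^{1,2}_{\rm loc}$, so by polarisation $h$ does too. Since $\Xi=(t'-t)^{-1}\log(h_t^{-1}h_{t'})$ for almost all $t<t'$, also $\Xi\in W^{1,2}_{\rm loc}\cap L^\infty$. Consider the distributions
$$Q_{i\bar j} = \partial_i\partial_{\bar j}h-(\partial_{\bar j}h)h^{-1}\partial_ih,$$
with indices running over the coordinates of $b$ and $\zeta$. For each constant vector $\xi$, the form $(\xi^*Q_{i\bar j}\xi)$ is semipositive. For smooth $h$, this follows by minimising the complex Hessian of $\xi^*h\xi$ over the first derivative of $\xi$. In general, the mollifications of $h$ satisfy the psh hypothesis, and converge in $W^{1,2}_{\rm loc}$ and boundedly almost everywhere. So the inequality passes to the limit.

Now $\partial_\zeta h=\partial_{\bar\zeta}h=\frac12h\Xi$ gives $Q_{\zeta\bar\zeta}=0$. Semipositivity then forces $0=Q_{\zeta\bar j}=\frac12h\,\partial_{\bar j}\Xi$ for all $j$.
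\end{proof}

\begin{proposition}\label{prop:rigid} Let $\phi_t$, $t\in[0,T]$, be a bounded subgeodesic, Lipschitz in $t$, along which $\scL$ is affine. Then there are a holomorphic one-parameter group $g_\zeta\in G$ and $c\in\R$ with $\phi_t=g_\zeta\cdot\phi_0+ct$ for $t=\mathrm{Re}\,\zeta\in[0,T]$.
\end{proposition}

\begin{proof} For almost every $b\in B^\circ$ the convex function $\ell_{\phi_t}(b)$ is affine. Theorem \ref{thm:bo} gives $g_{\zeta,b}\in\Aut(X_b)$ and $c(b)$ with $\phi_t=g_{\zeta,b}\cdot\phi_0+c(b)t$ on $X_b$. Write the action of $g_{\zeta,b}^*$ on $H^0(X_b,pL)$ as $e^{\zeta\Theta_b}$. For imaginary $\zeta$ it preserves the norm $\|\cdot\|_{b,0}$ of \eqref{eq:L2}, so $\Theta_b$ is self-adjoint. Changing variables in \eqref{eq:L2},
$$\|s\|^2_{b,\zeta}=e^{-(p+1)c(b)t}\|e^{-t\Theta_b}s\|^2_{b,0}.$$
Locally over $B^\circ$, Lemma \ref{lem:matrix} thus applies to the dual metric. Taking $p=0$ shows that the real function $c(b)$ is holomorphic, hence constant. Subtracting $ct$, we may assume it vanishes. Taking $p$ large then shows that $\Theta$ is a holomorphic endomorphism of $\scV_p|_{B^\circ}$.

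The action of $e^{\zeta\Theta}$ on $\pr(\scV_p)$ preserves almost every $X_b$, hence preserves $X^\circ=\pi^{-1}(B^\circ)$. We obtain automorphisms $g_\zeta$ of $(X^\circ,pL)$ over $B^\circ$. The identity $g_\zeta\cdot\phi_0=\phi_t$ holds almost everywhere on $X^\circ$, hence everywhere, as both sides are $\omega_0$-psh.

It remains to cross the degenerate fibres. Since $\phi_0$ and $\phi_t$ are bounded on all of $X$, the map $g_\zeta$ and its inverse preserve the bounded holomorphic sections over $X^\circ$ of each multiple of $pL$. As $X$ is normal, these are exactly the global sections. So $g_\zeta$ acts on the section ring, and extends to an automorphism of $X$ over $B$.
\end{proof}

\noindent The elements $g_{is}$, $s\in\R$, preserve the sup norm of $\phi_0$ on $R_p$, so their closure is a compact torus. Thus $g_t$ is generated by a real cocharacter of a torus in $G$. It does not depend on $T$, since $\Theta$ is determined by the norms \eqref{eq:L2} for small $t$.

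\begin{proof}[Proof of Theorem \ref{thm:unique}] Join two solutions by a geodesic. By Proposition \ref{prop:min} and convexity, $\scD$ is constant along it, so $\scL$ is affine and Proposition \ref{prop:rigid} applies.

Let $H\subset G$ be the stabiliser of $\omega=\omega_0+dd^c\phi$. It fixes $\phi$ by invariance of $\scL$, so it is compact. For $g\in G$, the argument just given shows that $g^*\omega=g_1^*\omega$ with $g_1\in\exp(i\operatorname{Lie}H)$. Hence $H$ is Zariski dense in $G$. So $G$ is reductive and $H$ is maximal compact.
\end{proof}

\section{Existence and K-polystability}\label{sec:existence}

\subsection{The ray of a valuation}

For a horizontal valuation $v$, put
$$P_\lambda=\sup\{\psi\in\PSH:\psi\leq0,\ v(\psi)\geq\lambda\},\qquad u^v_t={\sup_\lambda}^*(P_\lambda+t\lambda),$$
where $*$ denotes upper semicontinuous regularisation. Then $P_\lambda=0$ for $\lambda\leq0$. By \eqref{eq:kiselman}, $P_\lambda$ is itself a competitor in its definition whenever one exists.

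\begin{proposition}\label{prop:ray} The path $u^v_t$ is a geodesic ray of bounded potentials with $u^v_0=0$, and
\begin{enumerate}
\item $E(u^v_t)=tS(v)$;
\item $\lim_{t\to\infty}\scL(u^v_t)/t\leq A(v)$;
\item $\log\sup_X|s|^2e^{-pu^v_t}=-t\,v(s)+O(1)$ for each non-zero $s\in R_p$.
\end{enumerate}
\end{proposition}

\begin{proof} We first recall Siu's uniform global generation theorem \cite{demailly}: there is a line bundle $M$ on $Y$ such that $(p\rho^*L+M)\otimes\scJ_p(\psi)$ is globally generated for all $p$ and $\psi$. Fix a non-zero section $\sigma_0$ of $p_1\rho^*L-M$, for some $p_1$. Multiplication by $\sigma_0$ gives
\begin{equation}\label{eq:siu}H^0\big(Y,(p\rho^*L+M)\otimes\scJ_p(\psi)\big)\hookrightarrow R_{p+p_1}.\end{equation}
With \eqref{eq:demailly}, this shows that $P_\lambda=-\infty$ for $\lambda>T(v)$.

The curve $P_\lambda$ is concave and decreasing. Each $P_\lambda$ is the envelope of its own singularity type, since $v(\psi)$ depends only on the singularity type of $\psi$. So it is a bounded maximal test curve. By the Ross-Witt Nystr\"om correspondence \cite{RWN}, \cite[Section 3]{DZ}, $u^v$ is a geodesic ray with
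$$E(u^v_t)=t\int_0^{T(v)}\Big(\int_X\MA(P_\lambda)\Big)d\lambda.$$
We claim that $L^N\int\MA(P_\lambda)=\vol(v\geq\lambda)$ for $0<\lambda<T(v)$. By \cite[Theorem 1.1]{DX}, the left side is at most $\lim N!\,p^{-N}h^0(p\rho^*L\otimes\scJ_p(P_\lambda))$. By \eqref{eq:demailly} and continuity of the volume in $\lambda$, this is at most the right side. In the other direction, $P_\lambda$ is less singular than $p^{-1}\log\sum|s_i|^2$, with $s_i$ a basis of $F^{p\lambda}R_p$. The masses of these potentials tend to $\vol(v\geq\lambda)$ by Fujita approximation \cite{LM}, and mass is monotone in the singularity type \cite{WN}. This proves (i).

By \eqref{eq:kiselman}, $u^v_t\leq0$ on the region $\Omega_t=\{|z_i|^2<e^{-ta_i}\text{ for all } i\}$ of the polydisc. As $Z$ dominates $B$, we may centre the polydisc over any general $b$, with coordinates on $B$ among the remaining coordinates. Then
$$e^{-\ell_{u^v_t}(b)}\geq c_b\prod_i\int_{|z_i|^2<e^{-ta_i}}|z_i|^{2A_X(E_i)-2}=c_b'e^{-tA(v)},$$
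and (ii) follows from \eqref{eq:slopes}.

Finally, $p^{-1}\log|s|^2\leq P_{v(s)/p}+C\leq u^v_t-tv(s)/p+C$, while the Cauchy estimates give $\sup_{\Omega_t}|s|^2\geq ce^{-tv(s)}$. This proves (iii).
\end{proof}

\subsection{The valuation of a ray}

The next result is the main step. The inequality it gives has no error term, which is what allows us to treat polystability directly.

\begin{proposition}\label{prop:extract} Let $u_t\leq0$, $t>0$, be a subgeodesic ray in $\scE^1$ with $\sup_Xu_t$ bounded below. Suppose $\tau_0=\lim_{t\to\infty}\scL(u_t)/t$ is negative. Then there is a horizontal valuation $w$ with
$$u_t\leq u^w_t+(\tau_0-A(w))t\qquad\text{for all }t>0.$$
In particular $E(u_t)\leq(\tau_0+S(w)-A(w))t$.
\end{proposition}

\begin{proof} Being convex and bounded above, $u_t$ decreases in $t$, and its limit is not identically $-\infty$. By Kiselman's minimum principle, $\psi_\tau=\inf_{t>0}(u_t-t\tau)$ lies in $\PSH$ for $\tau\leq0$. It is non-positive, concave and decreasing in $\tau$, and $u_t=\sup_{\tau\leq0}(\psi_\tau+t\tau)$.

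\emph{Step 1: horizontal divisors.} Let $\tau_0<\tau\leq0$. If $e^{-\psi_\tau}$ were integrable on almost every fibre, then $\ell_{u_t}\geq t\tau+\ell_{\psi_\tau}$ and \eqref{eq:slopes} would give $\tau_0\geq\tau$. By Fubini, $e^{-\psi_\tau}dV$ is therefore not locally integrable over any dense Zariski open subset of $B$.

Let $r$ be conjugate to an exponent $q>1$ for which $dV$ has $L^q$ density. Write $|\scJ_p|^2$ for the sum of squares of local generators of $\scJ_p(\psi_\tau)$. For $p>r$ we have pointwise
$$e^{-\psi_\tau}\leq|\scJ_p|^{-2/(p-r)}+\big(|\scJ_p|^2e^{-p\psi_\tau}\big)^{1/r},$$
because wherever $e^{-\psi_\tau}$ exceeds the first term, it is less than the second. The second term is locally $dV$-integrable by H\"older's inequality. So the first fails to be, over every dense Zariski open subset of $B$. On a log resolution of $\scJ_p$ there is then a prime divisor $F$ \emph{dominating} $B$ with $A(F)\leq\ord_F(\scJ_p)/(p-r)$. By \eqref{eq:demailly}, $\ord_F(\psi_\tau)\geq(1-r/p)A(F)$.

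Let $\tau\downarrow\tau_0$ and $p\to\infty$. After rescaling, we obtain horizontal divisorial valuations $v_j$ with $A(v_j)=1$ and $\liminf_jv_j(\psi_\tau)\geq1$ for every $\tau>\tau_0$.

\emph{Step 2: the limit.} For an effective Cartier divisor $D$ on $X$, we have $v_j(D)\leq1/\lct(D)$. So the limit $v=\lim v_j$ along a non-principal ultrafilter is a real valuation on $\C(X)$, trivial on $\C(B)$, and $v(\mfa)=\lim v_j(\mfa)$ for each ideal $\mfa$ on $Y$ or $X_\eta$. By \eqref{eq:demailly} and $A_Y\leq CA$,
$$v(\scJ_p(\psi_\tau))\geq p-C\qquad\text{for }\tau>\tau_0.$$
In particular $v$ is non-trivial. Its valuation ideals $\mfa_q=\{v\geq q\}$ on $X_\eta$ satisfy $\lct(\mfa_q)\leq\lim1/v_j(\mfa_q)\leq1/q$. Theorem \ref{thm:xu} gives a horizontal valuation $w$ with $A(w)\leq1$ and $w(\mfa_q)\geq q$. Taking powers, $w(s)\geq v(s)$ for all $s\in R_p$. By \eqref{eq:siu}, $w(\scJ_p(\psi_\tau))\geq v(\scJ_p(\psi_\tau))-w(\sigma_0)$. Dividing by $p$ and letting $p\to\infty$, we find
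$$w(\psi_\tau)\geq1\geq A(w)\qquad\text{for }\tau>\tau_0.$$

\emph{Step 3: scaling.} The function $f(\tau)=w(\psi_\tau)$ is finite, convex and non-decreasing on $(-\infty,0]$. It is continuous at $\tau_0<0$, so $f(\tau_0)\geq A(w)$. Let $a\geq0$ be a subgradient at $\tau_0$. If $a=0$, then $f\geq A(w)$ everywhere, and so $u_1\leq P_{A(w)}$, with $P_\lambda$ the envelopes of $w$. This is impossible, as $u_1\in\scE^1$ has zero Lelong numbers on every smooth model. Replacing $w$ by $w/a$, we obtain
$$w(\psi_\tau)\geq A(w)+\tau-\tau_0\qquad\text{for all }\tau\leq0.$$
Thus $\psi_\tau\leq P_{A(w)+\tau-\tau_0}$. Adding $t\tau$ and taking the supremum over $\tau$ proves the result.
\end{proof}

\subsection{The correspondence}

Let $\xi$ be a real cocharacter of a torus in $G$, and $s_i$ a weight basis of $R_p$ with $\xi$-weights $\lambda_i$, for $p$ large. Put
$$\phi^\xi_t=\frac1p\log\sum_ie^{t\lambda_i}|s_i|^2=g_t\cdot\phi^\xi_0,\qquad\text{where } g_t^*s_i=e^{t\lambda_i/2}s_i.$$
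Then $E(\phi^\xi_t)$ is affine in $t$, and its slope is the limit as $p\to\infty$ of the mean of the $\lambda_i/p$ \cite{BHJ2}.

\begin{lemma}\label{lem:invariant} If $A(v)\geq S(v)$ for all horizontal $v$, then $E$ and $\scD$ are $G$-invariant.
\end{lemma}

\begin{proof} The difference $\chi(g)=E(g\cdot\phi)-E(\phi)$ is independent of $\phi$, and is a continuous homomorphism $G\to\R$. It vanishes on compact subgroups. It grows at most logarithmically in the norms of $g^{\pm1}$ on $R_p$, so it also vanishes on unipotent one-parameter subgroups. By the Jordan decomposition, it remains to treat the groups $g_t$ above.

For a suitable $C$, the ray $u_t=\phi^\xi_t-t\max_i\lambda_i/p-C$ is non-positive with $\sup u_t$ bounded. If $\scL$ has slope zero along it, then $\scD$ has non-negative slope because $E(u_t)\leq0$. If $\scL$ has negative slope, the same follows from Proposition \ref{prop:extract}. But $\scD(u_t)=\scD(u_0)-\chi(g_t)$. Using both $\xi$ and $-\xi$ gives $\chi(g_t)=0$.
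\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(iii)$\Rightarrow$(i). After acting by $G$ and adding constants, a minimising sequence for $\scD$ lies in some $\scE^1_C$. There $\scD$ is lower semicontinuous by Lemma \ref{lem:L}. So a minimiser exists, and Proposition \ref{prop:min} applies.

(i)$\Rightarrow$(ii). Let $\phi$ be a solution, with $|\phi|\leq C$, and let $v$ be horizontal. As $\scD$ is bounded below, Proposition \ref{prop:ray} gives
$$0\leq\lim_{t\to\infty}\scD(u^v_t)/t\leq A(v)-S(v).$$
Suppose $A(v)=S(v)$. Let $\gamma^T_t$, $t\in[0,T]$, be the geodesic from $\phi$ to $u^v_T-C$. By maximality, $u^v-C\leq\gamma^T\leq u^v+C$, and $\gamma^T$ increases with $T$. The regularised limit $\gamma$ is a subgeodesic ray from $\phi$, Lipschitz in $t$, along which $E$ is affine. By convexity,
$$\scD(\gamma^T_t)\leq\scD(\phi)+\frac tT\big(\scD(u^v_T)-\scD(\phi)\big)\longrightarrow\scD(\phi).$$
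So $\scD$ is constant along $\gamma$, and $\scL$ is affine. Proposition \ref{prop:rigid} gives $u^v_t=g_t\cdot\phi+ct+O(1)$, with $g_t$ generated by a real cocharacter $\xi$. Substituting this in Proposition \ref{prop:ray} (iii) yields \eqref{eq:product}. So $v$ is a product valuation.

(ii)$\Rightarrow$(iii). By Lemma \ref{lem:invariant}, $E$ and $\scD$ are $G$-invariant. In particular $J(g\cdot\phi)-J(\phi)=\sup g\cdot\phi-\sup\phi$. Suppose $\scD$ is not coercive. Choosing representatives that minimise $J$ in their orbit up to an error of one, we find $\phi_j$ with
$$\sup\phi_j=0,\qquad\sup g\cdot\phi_j\geq-1\ \text{ for all }g\in G,\qquad\scD(\phi_j)<j^{-1}J(\phi_j)-j.$$
These conditions survive truncation at a sufficiently negative level, so we may take $\phi_j$ bounded. As $\scD$ is bounded on each $\scE^1_C$, we have $T_j=J(\phi_j)\to\infty$.

Let $u^j_t$, $t\in[0,T_j]$, be the geodesic from $0$ to $\phi_j$. Then $\phi_j\leq u^j_t\leq0$ and $E(u^j_t)=-t$. By convexity $\scD(u^j_t)\leq\scD(0)+t/j$ for large $j$. By compactness of psh functions, a subsequence converges to a subgeodesic ray $u$, and convexity in $t$ gives $u^j_t\to u_t$ in $L^1$ for each $t>0$. Hartogs' lemma, semicontinuity of $E$ and Lemma \ref{lem:L} give
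\begin{equation}\label{eq:limit}\sup u_t=0,\quad\sup g\cdot u_t\geq-1\ \text{ for all } g,\quad E(u_t)\geq-t,\quad\scL(u_t)\leq\scD(0)-t.\end{equation}
Thus $\tau_0\leq-1$, and Proposition \ref{prop:extract} gives a horizontal $w$ with $-1\leq\tau_0+S(w)-A(w)$. By K-polystability, $\tau_0=-1$ and $A(w)=S(w)$, and $w$ is a product valuation. Moreover
\begin{equation}\label{eq:dominate}u_t\leq u^w_t-(1+S(w))t.\end{equation}

Let $\xi$ and $c$ be as in \eqref{eq:product}. The limiting mean weight of $\xi$ vanishes by $G$-invariance of $E$, so $c=S(w)$. By Proposition \ref{prop:ray} (iii), $\phi^\xi_t+ct\leq u^w_t+C$. Hence $f_t=g_t^{-1}\cdot u^w_t-ct$ satisfies $f_t\geq\phi':=\phi^\xi_0-C$ and $E(f_t)=0$. The energy difference is an average of $N+1$ integrals of $f_t-\phi'\geq 0$, so
$$\int_X(f_t-\phi')\MA(\phi')\leq(N+1)(E(f_t)-E(\phi')).$$
As $\phi'$ is smooth, it follows that $\sup f_t$ is bounded above. Now \eqref{eq:dominate} gives $\sup g_t^{-1}\cdot u_t\leq C-t$, which contradicts \eqref{eq:limit}.
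\end{proof}

\section{Results in adiabatic classes}\label{sec:adiabatic}

\subsection{Slope stability}

Let $d=\beta^n$, and write $S_k$ for the invariant $S$ of $L_k$. For a torsion-free sheaf $\scF$ on $B$, put $\scF(l)=\scF\otimes\beta^l$ and $\slope\scF=c_1(\scF)\cdot\beta^{n-1}/(d\rk\scF)$. A horizontal valuation $v$ filters $\scV_p=\pi_*(pL)$ by the subsheaves $\scV^\lambda_p=\{v\geq\lambda\}$. These are saturated, because $v$ is trivial on $\C(B)$. With $r_p=\rk\scV_p$, define
\begin{align*}S_\eta(v)&=\lim_p\frac1{pr_p}\int_0^\infty\rk\scV^\lambda_p\,d\lambda,\\ \sigma(v)&=\lim_p\frac1{p^2r_p}\int_0^\infty\rk\scV^\lambda_p\,\big(\slope\scV^\lambda_p-\slope\scV_p\big)\,d\lambda.\end{align*}
The first is the expected vanishing order on the generic fibre. Lemmas \ref{lem:fg} and \ref{lem:curve} show that the second limit exists whenever it is needed in the following definition.

\begin{definition} The fibration $\pi$ is \emph{slope semistable} if $A(v)\geq S_\eta(v)$ for all horizontal $v$, and $\sigma(v)\leq0$ whenever equality holds. It is \emph{slope stable} if moreover $\sigma(v)<0$ whenever $A(v)=S_\eta(v)$.
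\end{definition}

\begin{lemma}\label{lem:fg} We have $A\geq S_\eta$ on all horizontal valuations if and only if the geometric generic fibre $X_{\bar\eta}$ is K-semistable. In that case, if $A(v)=S_\eta(v)$, then $v$ has a unique extension $\bar v$ to $X_{\bar\eta}$, it satisfies $A(\bar v)=S(\bar v)$, and $\gr_v\bigoplus_pH^0(X_\eta,pL)$ is finitely generated.
\end{lemma}

\begin{proof} The extensions $\bar v$ of $v$ are finite in number, are Galois conjugate, and have log discrepancy $A(v)$. By Galois descent, the base change of the filtration of $v$ is the intersection of their filtrations. So $S_\eta(v)\leq S(\bar v)$, which proves one implication. The other is Zhuang's theorem that geometric K-instability is detected by a geometrically irreducible divisor over the ground field \cite{zhuang}.

If $A(v)=S_\eta(v)$, then $S_\eta(v)=S(\bar v)=A(\bar v)$ for each extension. The filtrations of any two extensions then have $d_1$-distance zero, which forces the valuations to agree \cite{BJ-na}. As $\bar v$ computes $\delta(X_{\bar\eta})=1$, its graded ring is finitely generated by \cite[Theorem 1.2]{LXZ}.
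\end{proof}

Let $\Gamma\subset B$ be a very general complete intersection curve of $n-1$ members of $|\beta|$, so that $X_\Gamma=\pi^{-1}(\Gamma)$ is klt. By Bertini, the snc data defining $v$ restrict to define a valuation $v_\Gamma$ on $X_\Gamma$, with $A(v_\Gamma)=A(v)$. By generic base change, its filtration is given by the sheaves $\scV^\lambda_p|_\Gamma$. One curve serves for countably many valuations. For $j\in\N$, let $\Sigma_j(v)$ be the expected vanishing order of $v_\Gamma$ on $(X_\Gamma,L_j)$, which does not depend on the very general curve. Put
$$\sigma_j(v)=(j+\kappa)\big(\Sigma_j(v)-S_\eta(v)\big),\qquad\kappa=\lim_p\frac{\slope\scV_p}p>0.$$

\begin{lemma}\label{lem:curve} There are constants $C$ and $C_j$, independent of $v$, with $C$ also independent of $j$, such that:
\begin{enumerate}
\item $\sigma_j(v)\leq CA(v)$;
\item $S_k(v)\leq S_\eta(v)+n\sigma_j(v)k^{-1}+C_jA(v)k^{-2}$ for all $k>j$.
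\end{enumerate}
If the graded ring of $v$ on $X_\eta$ is finitely generated, then $\sigma(v)$ exists and equals $\sigma_j(v)$ for $j\gg0$.
\end{lemma}

\begin{proof} Write $r_p\sim ep^m$. By Riemann-Roch,
$$h^0(X_\Gamma,pL_j)\sim ed(j+\kappa)p^{m+1},\qquad\frac{L_k^N}{N!}=\frac{ed}{n!}\big(k^n+n\kappa k^{n-1}+O(k^{n-2})\big).$$
Both $S_\eta(v)$ and $\Sigma_j(v)$ are at most $CA(v)$, since $X_\eta$ has positive $\alpha$-invariant. Intersecting with $L^m$ gives a constant $c>0$ with $h^0(\Gamma,\scV_p(l))=0$ for $l<-cp$. For $\scF=\scV^\lambda_p$, raising $l$ by one raises $h^0(\Gamma,\scF(l))$ by at most $d\rk\scF$. Therefore $(j+\kappa)\Sigma_j\leq(j+c)S_\eta$, which gives (i).

Restricting successively to the hyperplanes that cut out $\Gamma$ gives
$$h^0(B,\scF(pk))\leq\sum_{i\in\N^{n-1}}h^0\big(\Gamma,\scF(pk-|i|)\big).$$
Only terms with $|i|\leq p(k+c)$ contribute, and each is at most
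$$h^0(\Gamma,\scF(pj))+d\rk\scF\cdot\max\big(p(k-j)-|i|,0\big).$$
Summing, integrating over $\lambda$ and letting $p\to\infty$, we obtain
$$\big(k^n+n\kappa k^{n-1}+O(k^{n-2})\big)S_k\leq(k-j)^nS_\eta+n(k+c)^{n-1}(j+\kappa)\Sigma_j.$$
Expanding in $k$ gives (ii).

For the last claim, clear denominators to represent generators of the graded ring by global sections of multiples of one $L_{j_0}$. Monomials in these show that $\scV^\lambda_p(pj)$ is generically generated by global sections, for all $p$, $\lambda$ and $j\geq j_0$. Its $h^1$ on $\Gamma$ is then at most its rank times the genus. So
$$h^0(\Gamma,\scV^\lambda_p(pj))=d\rk\scV^\lambda_p\,\big(\slope\scV^\lambda_p+pj+O(1)\big),$$
and integrating over $\lambda$ gives $\sigma_j(v)=\sigma(v)$.
\end{proof}

\subsection{Slope stability and existence}

We need to pass to a limit of valuations without losing degree. A pointwise limit, as in Proposition \ref{prop:extract}, would not control the degrees, so we take a generic limit.

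\begin{proposition}\label{prop:generic} Let $v_i$ be horizontal valuations with $A(v_i)=1$ and $\liminf_i\Sigma_j(v_i)\geq1$ for every $j$. Then there is a horizontal valuation $w$ with $A(w)\leq1$ and $\Sigma_j(w)\geq1$ for every $j$.
\end{proposition}

\begin{proof} For a saturated subsheaf $\scF\subset\scV_p$, let $\mov_j(\scF)$ be the top self-intersection of the moving part of the linear system $H^0(\Gamma,\scF(pj))$, computed on a resolution of its base ideal on $X_\Gamma$, for general $\Gamma$. It increases with $\scF$. Put
$$\Sigma_{j,p}(v)=\frac1{p^{m+2}(L_j|_{X_\Gamma})^{m+1}}\int_0^\infty\mov_j(\scV^\lambda_p)\,d\lambda.$$
The uniform Fujita approximation theorem \cite[Theorem 5.3]{BlJ} states that $0\leq\Sigma_j-\Sigma_{j,p}\leq CA/p$, with $C$ depending only on the polarised klt variety $(X_\Gamma,L_j)$. Using one curve for all $i$, we get
\begin{equation}\label{eq:fujita}\liminf_i\Sigma_{j,p}(v_i)\geq1-C_j/p.\end{equation}

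\emph{Step 1: boundedness.} Let $W^\lambda_{p,l}(v)=H^0(B,\scV^\lambda_p(l))$. For a subspace $W\subset H^0(B,\scV_p(l))$, let $\langle W\rangle\subset\scV_p$ be the saturated subsheaf it generates. We claim that given $j$ and $p$, there is an $l$ such that
\begin{equation}\label{eq:bounded}\mov_j(\scV^\lambda_p)=\mov_j\langle W^\lambda_{p,l}(v)\rangle\qquad\text{for all }v\text{ and }\lambda.\end{equation}
By the Grauert-M\"ulich theorem \cite[Theorem 3.1.2]{HL}, restriction to a general $\Gamma$ raises the maximal slope of a torsion-free sheaf of rank at most $r_p$ by at most a constant $c_p$. Let $\scG\subset\scV^\lambda_p$ be the step of the Harder-Narasimhan filtration collecting the slopes $\geq-pj-c_p$. Then $(\scV^\lambda_p/\scG)(pj)$ has no sections on $\Gamma$, so $\mov_j(\scG)=\mov_j(\scV^\lambda_p)$. The sheaves $\scG$ are saturated in $\scV_p$ with slope bounded below. By Grothendieck's lemma they form a bounded family \cite[Lemma 1.7.9]{HL}. Hence $\scG(l)$ is globally generated for a uniform $l$, and $\scG\subset\langle W^\lambda_{p,l}(v)\rangle\subset\scV^\lambda_p$. This proves \eqref{eq:bounded}.

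\emph{Step 2: the generic limit.} Let $\Bbbk\subset\C$ be a countable algebraically closed field of definition for $\pi$, $L$ and $\beta$. Fix a non-principal ultrafilter on $\N$. The ultrapower of $\C$ is algebraically closed with the cardinality of the continuum, so is isomorphic to $\C$ over $\Bbbk$. Fixing an isomorphism assigns a limit $x$ to each sequence $x_i$ of complex points of a $\Bbbk$-variety, compatibly with products. The point $x$ lies in a given $\Bbbk$-constructible set exactly when $x_i$ does for ultrafilter-most $i$.

Apply this to the points $W^\lambda_{p,l}(v_i)$ of Grassmannians, for $\lambda\in\Q_{\geq0}$. The limits $W^\lambda_{p,l}$ decrease in $\lambda$, and satisfy $W^\lambda_{p,l}\cdot W^{\lambda'}_{p',l'}\subset W^{\lambda+\lambda'}_{p+p',l+l'}$. The function $W\mapsto\mov_j\langle W\rangle$ is constructible over $\Bbbk$, by generic flatness and Noetherian induction. For fixed $j$ and $p$, the integrands defining $\Sigma_{j,p}(v_i)$ are monotone, uniformly bounded and of uniformly bounded support. So their integrals pass to the limit. With $l$ as in \eqref{eq:bounded}, we deduce from \eqref{eq:fujita} that
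\begin{equation}\label{eq:mov}\frac1{p^{m+2}(L_j|_{X_\Gamma})^{m+1}}\int_0^\infty\mov_j\langle W^\lambda_{p,l}\rangle\,d\lambda\geq1-C_j/p,\end{equation}
where the integrand is extended monotonically to real $\lambda$.

\emph{Step 3: the valuation.} Let $\mfa_q$ be the ideal on $X_\eta$ generated by all the spaces $W^q_{p,l}$. This is a graded sequence, non-zero by \eqref{eq:mov}. Each $\mfa_q$ is generated by finitely many of these spaces. The corresponding spaces $W^q_{p,l}(v_i)$ generate an ideal on which $v_i\geq q$, so whose log canonical threshold is at most $1/q$. This condition is constructible, so $\lct(\mfa_q)\leq1/q$.

Theorem \ref{thm:xu} gives a horizontal $w$ with $A(w)\leq1$ and $w(\mfa_q)\geq q$. Taking powers, $W^\lambda_{p,l}\subset W^\lambda_{p,l}(w)$. By \eqref{eq:mov}, $\Sigma_j(w)\geq\Sigma_{j,p}(w)\geq1-C_j/p$ for all $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slope}] Suppose $\pi$ is slope stable. We claim that for $k\gg0$, we have $A>S_k$ on all horizontal valuations. Otherwise there are $k_i\to\infty$ and $v_i$ with $S_{k_i}(v_i)\geq A(v_i)=1\geq S_\eta(v_i)$. By Lemma \ref{lem:curve}, $S_\eta(v_i)\to1$ and $\liminf_i\sigma_j(v_i)\geq0$ for each $j$. So Proposition \ref{prop:generic} applies. The valuation $w$ it produces satisfies
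$$(j+\kappa)(1-S_\eta(w))\leq\sigma_j(w)\leq C\qquad\text{for all }j.$$
Thus $S_\eta(w)\geq1\geq A(w)$, and so $S_\eta(w)=A(w)=1$. Then $\sigma_j(w)\geq0$ for all $j$, and Lemmas \ref{lem:fg} and \ref{lem:curve} give $\sigma(w)\geq0$. This contradiction proves the claim.

Theorem \ref{thm:main} now gives a $\pi$-Einstein metric in $c_1(L_k)$. By Theorem \ref{thm:unique}, it is unique provided the reductive group $G$ contains no non-trivial torus. If $\xi\neq0$, the limiting mean weight of $\xi$ is zero, so its maximal weight is positive. The ray $u_t$ in the proof of Lemma \ref{lem:invariant} then has $\scL$ and $E$ of equal negative slope. Proposition \ref{prop:extract} gives a valuation with $A\leq S_k$, contrary to the claim.

Conversely, suppose $A\geq S_k$ for arbitrarily large $k$, and fix $v$. For $p_0$ sufficiently divisible, let $F'$ be the filtration of $\bigoplus_q\scV_{qp_0}$ generated by the sheaves $\scV^\lambda_{p_0}$. It is contained in the filtration of $v$. We define $S_k(F')$, $S_\eta(F')$ and $\sigma(F')$ by the same formulae, so that $S_k(F')\leq S_k(v)$.

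The algebra $\gr_{F'}$ is generated over $\scO_B$ in degree one, and is graded by a finitely generated subgroup of $\R$. It thus defines a projective $B$-scheme with a torus action. By equivariant Riemann-Roch, the total weight $\sum_\lambda\lambda\,\chi(\gr^\lambda_{F'}\scV_{qp_0}(l))$ is a polynomial in $(q,l)$ of degree at most $N+1$, for $q\gg0$ (compare \cite[Section 3]{BHJ1}). For $k$ large, Serre vanishing shows that its values at $l=qp_0k$ compute $S_k(F')$. Its two leading coefficients in $l$ are determined by ranks and degrees. Hence $S_k(F')$ is a rational function of $k$, with
\begin{equation}\label{eq:expansion}S_k(F')=S_\eta(F')+n\sigma(F')k^{-1}+O(k^{-2}).\end{equation}
So $A(v)\geq S_\eta(F')$. Letting $p_0\to\infty$ gives $A(v)\geq S_\eta(v)$, by Fujita approximation \cite{LM}.

Suppose equality holds. By Lemma \ref{lem:fg}, for $p_0$ sufficiently divisible $F'$ agrees with the filtration of $v$ at the generic point of $B$. Then $S_\eta(F')=A(v)$, and \eqref{eq:expansion} gives $\sigma(F')\leq0$. With $j=j_0$ as in the proof of Lemma \ref{lem:curve}, the argument there gives $\sigma(F')=(j+\kappa)(\Sigma_j(F')-S_\eta(v))$. By Fujita approximation on $X_\Gamma$, $\Sigma_j(F')\to\Sigma_j(v)$ as $p_0\to\infty$. Thus $\sigma(v)=\sigma_j(v)\leq0$.
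\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mori}] By Lemma \ref{lem:fg} and Theorem \ref{thm:slope}, it suffices to exclude $A(v)=S_\eta(v)$. In that case $\bar v$ is Galois invariant, and by K-polystability it is induced by a real cocharacter $\xi\neq0$ \cite{LXZ} of the reductive group $\Aut_0(X_{\bar\eta})$ \cite{ABHLX}. The stabiliser of $\bar v$ is the parabolic subgroup of $\xi$, which is thus defined over $\C(B)$. A reductive group containing no split torus has no proper parabolic subgroup over its field of definition, so $\xi$ is central. Being Galois invariant, it yields a split torus in the centre. This is a contradiction.

For a terminal threefold Mori fibre space, $X_\eta$ is a smooth conic or a smooth del Pezzo surface of Picard number one. A conic with a $\mathbb G_m$-action has a rational point, so is $\pr^1$. Such a del Pezzo surface is $\pr^2$, a quadric, or of degree at most six. In the last case it is geometrically K-polystable \cite{tian-surfaces}, with finite automorphism group unless the degree is six. In degree six, a split torus would force the Galois group to act on the hexagon of lines through a group of order at most two fixing a vector. The Picard number would then be at least two.
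\end{proof}

\begin{remark} If $X=\operatorname{Proj}\operatorname{Sym}\scF$ for a vector bundle $\scF$, the same argument shows that the valuations with $A=S_\eta$ are given by weighted flags of saturated subsheaves $\scF_i\subset\scF$. Then $\sigma(v)$ is a positive combination of the numbers $\slope\scF_i-\slope\scF$. So slope stability of $\pi$ is Mumford stability of $\scF$.
\end{remark}

\subsection{Optimal symplectic connections}

We now assume the hypotheses of Theorem \ref{thm:osc}. A relatively K\"ahler form $\alpha$ splits $TX$ into vertical and horizontal parts, and
\begin{equation}\label{eq:volume}(\alpha+k\omega_B)^N=\binom Nnk^n\big(1+k^{-1}\Lambda_{\omega_B}\alpha_H+O(k^{-2})\big)\,\alpha^m\wedge\omega_B^n,\end{equation}
where $\alpha_H$ is its horizontal component. By \cite[Section 2.2]{DS-unique}, a fibrewise K\"ahler-Einstein form $\omega_X\in c_1(-K_{X/B})$ is an optimal symplectic connection if and only if $\Lambda_{\omega_B}(\omega_X)_H$ is orthogonal, on each fibre, to the holomorphy potentials of mean zero.

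\begin{proof}[Proof of Theorem \ref{thm:osc}] (i) Put $\alpha_k=\omega_k-k\omega_B$, and let $h_k$ be the normalised Ricci potential of $\alpha_k$ on $X_b$. By \eqref{eq:MA} and \eqref{eq:volume},
$$e^{h_k}=1+k^{-1}\big(\Lambda_{\omega_B}(\alpha_k)_H-c_k(b)\big)+O(k^{-2}),$$
with $c_k(b)$ the fibre average. So $\omega_X$ is fibrewise K\"ahler-Einstein, and the Futaki invariant of $X_b$ vanishes. That is, $\int_{X_b}f(e^{h_k}-1)\alpha_k^m=0$ for every holomorphy potential $f$ of $\alpha_k$. Multiplying by $k$ and letting $k\to\infty$ gives the required orthogonality.

(ii) We use the adiabatic method of \cite{fine, DS-osc}. After adding some $\pi^*dd^cf$ to $\omega_X$, the fibre average of $\Lambda_{\omega_B}(\omega_X)_H$ is constant. Take potentials relative to $\omega_X+k\omega_B$, so that $\nu_0$ is proportional to $\omega_X^m\wedge\omega_B^n$. With $\epsilon=1/k$, put
$$\Phi_\epsilon(\phi)=(\MA(\phi)-\nu_\phi)/\nu_0.$$
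This has mean zero and is smooth up to $\epsilon=0$. Write $\bar u$ for the fibre average of $u$ with respect to $\nu_\phi$. Then $D\Phi_0(0)u=\Delta_Vu+u-\bar u$. The kernel $\scK$ of this operator consists of the fibrewise holomorphy potentials, including functions on $B$. It is the space of sections of a vector bundle on $B$, and $D\Phi_0(0)$ is invertible on the smooth functions in $\scK^\perp$.

The linearisation $-D\Phi_\epsilon(\phi)$ is self-adjoint in $L^2(\nu_0)$, with quadratic form $Q(u)=\int|\partial u|^2\MA(\phi)-\int|u-\bar u|^2\nu_\phi$. If $\phi=O(\epsilon)$ and $\Phi_\epsilon(\phi)=O(\epsilon^2)$ smoothly, this gives
\begin{equation}\label{eq:Q}Q(u)=Q^V_\phi(u)+\epsilon Q^H(u)+O(\epsilon^2)\|u\|^2_{L^2_1},\end{equation}
where
$$Q^V_\phi(u)=\int_X\big(|\partial_Vu|^2-|u-\bar u|^2\big)\nu_\phi,\qquad Q^H(u)=\int_X|\partial_Hu|^2_{\omega_B}\nu_0.$$
Futaki's weighted Poincar\'e inequality \cite{futaki} says that $Q^V_\phi\geq0$ for all small $\phi$. As $Q^V_0$ vanishes on $\scK$, it follows that $Q^V_\phi(u)=O(\epsilon^2)$ for $u\in\scK$.

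We claim that if $u\in\scK$ and $Q^H(u)=0$, then $u$ is constant. Indeed, its vertical $(1,0)$-gradient $W$ satisfies $\iota_W\omega_X=\text{const}\cdot\bar\partial u$ on all of $X$. Apply $\bar\partial$ and evaluate on one vertical and one arbitrary vector. As $W$ is holomorphic on fibres, this gives $\bar\partial W=0$. So $W=0$, as $G$ is trivial, and the claim follows. Thus $Q^H$ defines a self-adjoint elliptic operator $P$ on $\scK$ whose kernel is the constants. Likewise $Q^V_0+Q^H\geq c\|\cdot\|^2_{L^2_1}$ on functions of mean zero, by Rellich's lemma. Since $Q^V_\phi\geq\epsilon Q^V_\phi$, Equation \eqref{eq:Q} gives
\begin{equation}\label{eq:gap}Q(u)\geq c'\epsilon\|u\|^2_{L^2_1}\qquad\text{for }u\text{ of mean zero}.\end{equation}

We next construct polynomials $\phi_r=O(\epsilon)$ in $\epsilon$ with $\Phi_\epsilon(\phi_r)=O(\epsilon^{r+1})$. By \eqref{eq:volume} and optimality, the order $\epsilon$ term of $\Phi_\epsilon(0)$ lies in $\scK^\perp$, so $\phi_1$ exists. Given $\phi_r$, add $\epsilon^ra$ with $a\in\scK$. This changes $\Phi_\epsilon$ by $O(\epsilon^{r+1})$, and by \eqref{eq:Q} it changes the $\scK$-component by $-\epsilon^{r+1}Pa+O(\epsilon^{r+2})$. Choose $a$ to cancel the $\scK$-component at order $\epsilon^{r+1}$. Then add $\epsilon^{r+1}a'$, with $a'\in\scK^\perp$, to cancel the rest. This gives $\phi_{r+1}$.

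Fix $s>N$. The operator $D\Phi_\epsilon(\phi_r)$ has smoothly bounded coefficients, and ellipticity constant of order $\epsilon$. By \eqref{eq:gap} and elliptic estimates, its inverse $L^2_s\to L^2_{s+2}$ on functions of mean zero has norm $O(\epsilon^{-K})$, with $K$ independent of $r$. The second derivative of $\Phi_\epsilon$ is uniformly bounded near $0$. For $r>2K$, the quantitative inverse function theorem gives a solution $\phi_r+O(\epsilon^{r+1-K})$ of $\Phi_\epsilon=0$. By Theorem \ref{thm:unique} this solution is independent of $r$ and $s$, up to a constant. So it converges to zero smoothly.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABHLX} J. Alper, H. Blum, D. Halpern-Leistner and C. Xu \emph{Reductivity of the automorphism group of K-polystable Fano varieties.} Invent. Math. 222 (2020).

\bibitem{bednarek} A. Bednarek \emph{Fano fibrations and twisted K\"ahler-Einstein metrics I.} arXiv:2512.21904.

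\bibitem{berman} R. Berman \emph{Relative K\"ahler-Ricci flows and their quantization.} Anal. PDE 6 (2013).

\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties.} J. Reine Angew. Math. 751 (2019).

\bibitem{BBGZ} R. Berman, S. Boucksom, V. Guedj and A. Zeriahi \emph{A variational approach to complex Monge-Amp\`ere equations.} Publ. Math. IH\'ES 117 (2013).

\bibitem{BBJ} R. Berman, S. Boucksom and M. Jonsson \emph{A variational approach to the Yau-Tian-Donaldson conjecture.} J. Amer. Math. Soc. 34 (2021).

\bibitem{berndtsson} B. Berndtsson \emph{A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry.} Invent. Math. 200 (2015).

\bibitem{BP} B. Berndtsson and M. P\u aun \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles.} Duke Math. J. 145 (2008).

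\bibitem{BlJ} H. Blum and M. Jonsson \emph{Thresholds, valuations, and K-stability.} Adv. Math. 365 (2020).

\bibitem{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi \emph{Monge-Amp\`ere equations in big cohomology classes.} Acta Math. 205 (2010).

\bibitem{BHJ1} S. Boucksom, T. Hisamoto and M. Jonsson \emph{Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs.} Ann. Inst. Fourier 67 (2017).

\bibitem{BHJ2} S. Boucksom, T. Hisamoto and M. Jonsson \emph{Uniform K-stability and asymptotics of energy functionals in K\"ahler geometry.} J. Eur. Math. Soc. 21 (2019).

\bibitem{BJ-na} S. Boucksom and M. Jonsson \emph{A non-Archimedean approach to K-stability, I: metric geometry of spaces of test configurations and valuations.} arXiv:2107.11221.

\bibitem{BJ-ytd} S. Boucksom and M. Jonsson \emph{On the Yau-Tian-Donaldson conjecture for weighted cscK metrics.} arXiv:2509.15016.

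\bibitem{CDS} X. Chen, S. Donaldson and S. Sun \emph{K\"ahler-Einstein metrics on Fano manifolds, I--III.} J. Amer. Math. Soc. 28 (2015).

\bibitem{DDL} T. Darvas, E. Di Nezza and C. H. Lu \emph{$L^1$ metric geometry of big cohomology classes.} Ann. Inst. Fourier 68 (2018).

\bibitem{DX} T. Darvas and M. Xia \emph{The volume of pseudoeffective line bundles and partial equilibrium.} Geom. Topol. 28 (2024).

\bibitem{DZ} T. Darvas and K. Zhang \emph{Twisted K\"ahler-Einstein metrics in big classes.} Comm. Pure Appl. Math. 77 (2024).

\bibitem{demailly} J.-P. Demailly \emph{Analytic methods in algebraic geometry.} International Press (2012).

\bibitem{DS-osc} R. Dervan and L. M. Sektnan \emph{Optimal symplectic connections on holomorphic submersions.} Comm. Pure Appl. Math. 74 (2021).

\bibitem{DS-moduli} R. Dervan and L. M. Sektnan \emph{Moduli theory, stability of fibrations and optimal symplectic connections.} Geom. Topol. 25 (2021).

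\bibitem{DS-unique} R. Dervan and L. M. Sektnan \emph{Uniqueness of optimal symplectic connections.} arXiv:2003.13626.

\bibitem{fine} J. Fine \emph{Constant scalar curvature K\"ahler metrics on fibred complex surfaces.} J. Differential Geom. 68 (2004).

\bibitem{fujita} K. Fujita \emph{A valuative criterion for uniform K-stability of $\Q$-Fano varieties.} J. Reine Angew. Math. 751 (2019).

\bibitem{futaki} A. Futaki \emph{K\"ahler-Einstein metrics and integral invariants.} Lecture Notes in Math. 1314, Springer (1988).

\bibitem{HPS} C. Hacon, M. Popa and C. Schnell \emph{Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and P\u aun.} Contemp. Math. 712 (2018).

\bibitem{hallam} M. Hallam \emph{Geodesics in the space of relatively K\"ahler metrics.} J. Lond. Math. Soc. 108 (2023).

\bibitem{hattori} M. Hattori \emph{On fibration stability after Dervan-Sektnan and singularities.} arXiv:2202.09992.

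\bibitem{HL} D. Huybrechts and M. Lehn \emph{The geometry of moduli spaces of sheaves.} Second edition, Cambridge University Press (2010).

\bibitem{JM} M. Jonsson and M. Musta\c t\u a \emph{An algebraic approach to the openness conjecture of Demailly and Koll\'ar.} J. Inst. Math. Jussieu 13 (2014).

\bibitem{LM} R. Lazarsfeld and M. Musta\c t\u a \emph{Convex bodies associated to linear series.} Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{li-valuative} C. Li \emph{K-semistability is equivariant volume minimization.} Duke Math. J. 166 (2017).

\bibitem{li-uniform} C. Li \emph{$G$-uniform stability and K\"ahler-Einstein metrics on Fano varieties.} Invent. Math. 227 (2022).

\bibitem{LXZ} Y. Liu, C. Xu and Z. Zhuang \emph{Finite generation for valuations computing stability thresholds and applications to K-stability.} Ann. of Math. 196 (2022).

\bibitem{mccarthy} J. B. McCarthy \emph{Canonical metrics on holomorphic fibre bundles.} arXiv:2202.11630.

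\bibitem{naumann} P. Naumann \emph{An approach to Griffiths conjecture.} arXiv:1710.10034.

\bibitem{ortu} A. Ortu \emph{Optimal symplectic connections and deformations of holomorphic submersions.} arXiv:2201.12562.

\bibitem{OS} A. Ortu and L. M. Sektnan \emph{Wall crossing for holomorphic submersions.} arXiv:2612.36786.

\bibitem{papazachariou} T. S. Papazachariou \emph{K-stability of adjoint foliated structures.} arXiv:2605.21995.

\bibitem{raufi} H. Raufi \emph{Singular hermitian metrics on holomorphic vector bundles.} Ark. Mat. 53 (2015).

\bibitem{RWN} J. Ross and D. Witt Nystr\"om \emph{Analytic test configurations and geodesic rays.} J. Symplectic Geom. 12 (2014).

\bibitem{SZ} S. Sun and J. Zhang \emph{K\"ahler-Ricci shrinkers and Fano fibrations.} arXiv:2410.09661.

\bibitem{tian-surfaces} G. Tian \emph{On Calabi's conjecture for complex surfaces with positive first Chern class.} Invent. Math. 101 (1990).

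\bibitem{tian} G. Tian \emph{K-stability and K\"ahler-Einstein metrics.} Comm. Pure Appl. Math. 68 (2015).

\bibitem{wang} Y. Wang \emph{On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations.} Math. Res. Lett. 19 (2012).

\bibitem{WN} D. Witt Nystr\"om \emph{Monotonicity of non-pluripolar Monge-Amp\`ere masses.} Indiana Univ. Math. J. 68 (2019).

\bibitem{xu} C. Xu \emph{A minimizing valuation is quasi-monomial.} Ann. of Math. 191 (2020).

\bibitem{yau} S.-T. Yau \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I.} Comm. Pure Appl. Math. 31 (1978).

\bibitem{ZZ} Y. Zhang and Z. Zhang \emph{The continuity method on Fano fibrations.} arXiv:1612.01348.

\bibitem{zhuang} Z. Zhuang \emph{Equivariant K-stability and optimal destabilization.} Invent. Math. 226 (2021).

\end{thebibliography}
\end{document}
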